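\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bs}{\backslash}
\newcommand{\At}{\mathcal{S}}
\newcommand{\add}{\mathrel{+{=}}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bat}{Bat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Kazhdan automata and solvability.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine which bi-reversible automata can be simulated by a bi-reversible automaton generating a Kazhdan group. They are the automata whose transitions are solvable, up to finite index and a finite subgroup. Necessity follows from a general theorem: a totally disconnected locally compact Kazhdan group is locally prosolvable modulo a compact normal subgroup. Sufficiency comes from a family of non-linear Kazhdan groups, each generated by permutations of the alphabet and one counter. We also show that infinite Kazhdan groups are generated by bi-reversible automata over every alphabet with at least two letters.
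\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a finite set. We write $X^*$ for the words over $X$ and $F_X$ for the free group on $X$. Elements of $X^{\N}$ are called \emph{tapes}.

\begin{definition}
An automaton $A$ over $X$ is a finite set of states $Q$, with an output $q(x)\in X$ and a new state $q|_x\in Q$ for all $q\in Q$, $x\in X$. It is bi-reversible if the maps $x\mapsto q(x)$, $q\mapsto q|_x$ and $(q,x)\mapsto(q(x),q|_x)$ are all bijective.
\end{definition}

The states act on words and tapes by $q(xw)=q(x)\,q|_x(w)$, and generate a group $G(A)$. The same formula defines the \emph{section} $g|_x\in G(A)$ of any $g\in G(A)$.

Glasner and Mozes \cite{GM} identified bi-reversible automata with certain square complexes covered by products of two trees. They used this to construct automata for which $G(A)$ is free, and others for which it is an infinite group with Kazhdan's property (T). Free groups were later realized over two letters \cite{VV,SVV}. Lamplighter groups \cite{BDR,SS} and affine arithmetic groups of any finiteness length \cite{CV} have also been realized, and restrictions were found in \cite{Fr}. As far as we know, the Kazhdan examples in the literature are still those of \cite{GM}. They are arithmetic lattices in $\operatorname{PGL}_3(\mathbb{Q}_p)$, and the automata have at least $14$ letters.

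Here we ask not for one Kazhdan automaton, but which automata can occur inside one.

\begin{definition}\label{def:sim}
An automaton $B$ over $Y$ simulates an automaton $A$ over $X$ if there are a subset $Y'\subset Y$ and a surjection $\theta:Y'\to X$ with the following property. For every state $q$ of $A$, some state $p$ of $B$ preserves $(Y')^*$ and satisfies $\theta\circ p=q\circ\theta$ on it.
\end{definition}

\noindent When distinct states of $A$ act differently, this implies that a subcomplex of the square complex of $B$ maps onto the square complex of $A$.

Let $A$ be bi-reversible, and let $K<G(A)$ be a finite subgroup closed under sections. The rule $Kg\mapsto Kg|_x$ defines an action of $F_X$ on $K\bs G(A)$ with finite orbits (see Section~\ref{sec:aut}).

\begin{definition}\label{def:as}
$A$ is almost solvable if, for some such $K$, there is a finite index subgroup of $F_X$ which induces a solvable group on every $F_X$-orbit in $K\bs G(A)$.
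\end{definition}

\begin{theorem}\label{thm:main}
For a bi-reversible automaton $A$ the following are equivalent.
\begin{enumerate}
\item $A$ is simulated by a bi-reversible automaton $B$ such that $G(B)$ has property (T).
\item $A$ is almost solvable.
\end{enumerate}
In this case $G(B)$ can be chosen infinite and not linear over any field. If (2) holds with $K$ trivial, then $\theta$ can be chosen bijective, so that $A$ is obtained by restricting states of $B$ to a sub-alphabet.
\end{theorem}

\begin{corollary}\label{cor:four}
Every bi-reversible automaton with at most four states is the restriction of a bi-reversible Kazhdan automaton to a sub-alphabet. There are bi-reversible automata that no bi-reversible Kazhdan automaton simulates.
\end{corollary}

Section \ref{sec:lc} proves that (1) implies (2). The main step does not involve automata.

\begin{theorem}\label{thm:tdlc}
A totally disconnected locally compact group $H$ with property (T) has a compact normal subgroup $C$ such that $H/C$ has an open prosolvable subgroup.
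\end{theorem}

\noindent The closest work is \cite{BEL,LB}, where counting composition factors yields homomorphisms from commensurators to abelian groups. Instead of counting the non-abelian factors we let the group permute them. For this we represent them by subnormal subgroups, following Wielandt \cite{Wi}.

Section \ref{sec:ex} contains the constructions. We first bring the alphabet down to its smallest possible size.

\begin{theorem}\label{thm:binary}
For every $d\ge2$ there is a bi-reversible automaton over $d$ letters which generates an infinite Kazhdan group.
\end{theorem}

\noindent This is a higher rank version of the affine constructions in \cite{SS,CV}; compare also \cite{BS}. We then construct Kazhdan groups $\Gamma_{m,r}$ and use them to prove that (2) implies (1). They are modelled on the groups of polynomial transvections in \cite{CK,BK}, and property (T) is checked by the method of angles \cite{DJ,EJ}. The new difficulty is that solvable automata mix different primes, so the transvections are not polynomial and one of the subgroups to be analysed is far from nilpotent.

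\section{Automata and locally compact groups.}\label{sec:lc}

\subsection{Automata}\label{sec:aut}
Sections satisfy $(gh)|_x=g|_{h(x)}h|_x$. An invertible transformation is \emph{finite-state} if it has finitely many iterated sections. The transformations defined by states of bi-reversible automata over $X$ form a group $\Bat(X)$, closed under sections \cite{MNS,GM}. An invertible automaton is bi-reversible exactly when, both in it and in its inverse, every letter permutes the states.

\begin{lemma}\label{lem:bir}
Every map $g\mapsto g|_x$ is a permutation of $\Bat(X)$. Conversely, let $G$ be a finitely generated group of finite-state transformations, closed under sections, on which these maps are injective. Then $G=G(A)$ for a bi-reversible $A$, whose states may be taken to include any given finite subset of $G$.
\end{lemma}
\begin{proof}
Every element of $\Bat(X)$ is a periodic point of $g\mapsto g|_x$, so this map is bijective. For the converse, let $Q\subset G$ be a finite generating set closed under sections. Then $Q^{-1}$ is closed under sections too, and every letter permutes both sets.
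\end{proof}

In particular $F_X$ acts on $G(A)$ with finite orbits. If $K$ is a subgroup closed under sections, then $(kg)|_x\in Kg|_x$ for $k\in K$, so the action descends to $K\bs G(A)$.

\subsection{The locally compact group associated with an automaton}
Let $A$ be bi-reversible and $G=G(A)$. Let $M=X^*\times G$ be the monoid in which
\begin{equation}\label{eq:M}
g\cdot x=g(x)\cdot g|_x\qquad(g\in G,\ x\in X).
\end{equation}
It acts on the set $G$ from the right by permutations, with $G$ acting by multiplication and letters by taking sections. The map $(g,x)\mapsto(g(x),g|_x)$ is a bijection $G\times X\to X\times G$, because $g^{-1}|_{g(x)}=(g|_x)^{-1}$. Hence $GX=XG$.

Let $D<\Sym(G)$ be generated by the letters. Then $DG=GD$ is a group. Denote its closure in $\Sym(G)$ by $H(A)$, and the closure of $D$ by $U$. The group $U$ is the stabilizer of $1\in G$, and it is compact because its orbits are finite. Thus $H(A)=UG$ is totally disconnected and locally compact, and $G$ is a cocompact lattice in it with $U\cap G=1$. Compare \cite{Fr}.

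\begin{proposition}\label{prop:as}
$A$ is almost solvable if and only if $H=H(A)$ has a compact normal subgroup $C$ such that $H/C$ has an open prosolvable subgroup.
\end{proposition}
\begin{proof}
Let $K<G$ be finite and closed under sections. As above $KX=XK$, so $V=UK$ is a compact open subgroup with $V\cap G=K$. By \eqref{eq:M}, the bijection $Kg\mapsto Vg$ from $K\bs G$ to $V\bs H$ is $F_X$-equivariant. Let $C\le V$ be the kernel of the action of $H$ on $V\bs H$. The open subgroup $UC/C$ of $H/C$ is the closure of the image of $F_X$ in $\Sym(K\bs G)$. The condition in Definition \ref{def:as} says precisely that this closure is virtually prosolvable.

Conversely, given $C$, put $V=UC$ and $K=V\cap G$. Then $K$ is finite and $V=UK$. By \eqref{eq:M}, $K$ is closed under sections. Since $C$ acts trivially on $V\bs H$, the image of $U$ in $\Sym(K\bs G)$ is virtually prosolvable.
\end{proof}

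\subsection{Composition factors}
Let $V$ be a profinite group. Call a closed subgroup $S$ \emph{subnormal} if $SL$ is subnormal in $V$ for every open normal $L\lhd V$. We use three elementary facts.
\begin{itemize}
\item[(a)] If $N\lhd V$ is open and $S\le N$, then $S$ is subnormal in $N$ if and only if it is subnormal in $V$. (It suffices to test with $L\le N$.)
\item[(b)] An open normal subgroup of a subnormal subgroup is subnormal.
\item[(c)] If $S\lneq S'$ are subnormal, then $S$ lies in a proper open normal subgroup of $S'$. (Choose $L$ with $SL\ne S'L$.)
\end{itemize}

\begin{definition}
An atom of $V$ is a closed subnormal subgroup $S$ which has a largest proper open normal subgroup $S_0$, with $S/S_0$ non-abelian. The set of atoms is denoted by $\At(V)$.
\end{definition}

\noindent By (a), the atoms of an open normal subgroup $N$ are the atoms of $V$ contained in $N$. For finite groups the next lemma is due to Wielandt \cite{Wi}.

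\begin{lemma}\label{lem:atoms}
For $N\lhd V$ open, $|\At(V)\setminus\At(N)|$ is the number of non-abelian composition factors of $V/N$.
\end{lemma}
\begin{proof}
By induction we may assume that $V/N$ is simple. If an atom $S$ is not in $N$, then $SN=V$. So $S\cap N=S_0$, and $V/N$ is non-abelian. It remains to show that for non-abelian $V/N$ there is exactly one such atom.

Let $\mathcal F$ be the family of open subnormal subgroups that map onto $V/N$. We claim that it is closed under intersections. Take chains $V=P_0\rhd P_1\rhd\cdots$ and $V=P'_0\rhd P'_1\rhd\cdots$ ending in two members of $\mathcal F$. The subgroups $P_{i-1}\cap P'_j$ and $P_i\cap P'_{j-1}$ are normal in $P_{i-1}\cap P'_{j-1}$, so their commutator lies in $P_i\cap P'_j$. Since $V/N$ is perfect, induction on $i+j$ shows that every $P_i\cap P'_j$ maps onto $V/N$. This proves the claim.

Put $S=\bigcap\mathcal F$. By compactness $SN=V$, and each $SL$ equals $PL$ for some $P\in\mathcal F$, so $S$ is subnormal. Every closed subnormal $S'$ with $S'N=V$ contains $S$, because $S'=\bigcap_L S'L$. By (b), a proper open normal subgroup of $S$ therefore does not map onto $V/N$, and so lies in $N$. Thus $S$ is an atom. Any other atom $S'\not\le N$ would contain $S$ properly, and (c) would give $S\le S'_0\le N$, a contradiction.
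\end{proof}

\subsection{Property (T) and local solvability}
\begin{proof}[Proof of Theorem \ref{thm:tdlc}]
Fix a compact open subgroup $U<H$. Let $\At$ be the union of the sets $\At(U')$ over all compact open subgroups $U'$. The group $H$ acts on $\At$ by conjugation.
\begin{enumerate}
\item \textbf{$\At(U)$ is commensurated.} Given $U'$, choose an open $N_1\lhd U$ inside $U'$, and then an open $N_2\lhd U'$ inside $N_1$. By Lemma \ref{lem:atoms}, $\At(N_2)$ is cofinite in both $\At(U)$ and $\At(U')$.

Moreover, stabilizers are open. Indeed, an atom of $U'$ is not contained in some open normal subgroup of $U'$, so by the same lemma its $U'$-orbit is finite.

\item \textbf{An invariant set.} By (1), $H$ acts continuously and isometrically on the affine Hilbert space $1_{\At(U)}+\ell^2(\At)$. By \cite[Theorem 2.12.4]{BHV} it fixes a point $f$. The set $\At_0=\{f>1/2\}$ is $H$-invariant and differs from $\At(U)$ by a finite set. (This argument is standard; see \cite{Co}.)

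Put $\mathcal E=\At_0\setminus\At(U)$. After deleting finitely many finite orbits from $\At_0$, we may assume that every element of $\mathcal E$ has an infinite orbit.

\item \textbf{$\At_0$ generates a compact group.} Neumann's lemma \cite{Ne} says that a finite set whose points have infinite orbits can be moved off itself. So some $h\in H$ moves $\mathcal E$ into $\At_0\setminus\mathcal E\subset\At(U)$. Hence the members of $\mathcal E$ lie in one conjugate of $U$, and the closed subgroup $C_1$ which they generate is compact.

The group $U$ preserves $\At_0$ and $\At(U)$, so it normalizes $C_1$. Therefore $C_1U$ is a compact group containing every member of $\At_0$. The closed subgroup $C$ generated by these members is thus compact, and it is normal in $H$.

\item \textbf{The quotient.} Choose an open $N\lhd U$ which contains none of the finitely many members of $\At(U)\setminus\At_0$. Then all atoms of $N$ lie in $N\cap C$. By Lemma \ref{lem:atoms}, every finite continuous quotient of $N/(N\cap C)$ is solvable. So $NC/C$ is open and prosolvable.\qedhere
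\end{enumerate}
\end{proof}

\subsection{Restrictions on simulated automata}
\begin{proposition}\label{prop:nec}
If a bi-reversible automaton $B$ simulates a bi-reversible automaton $A$, and $G(B)$ has property (T), then $A$ is almost solvable.
\end{proposition}
\begin{proof}
The group $H(B)$ inherits (T) from its lattice $G(B)$ \cite[Theorem 1.7.1]{BHV}. By Theorem \ref{thm:tdlc} and Proposition \ref{prop:as}, $B$ is almost solvable. Let $K_B<G(B)$ and $N_B<F_Y$ be as in Definition \ref{def:as}.

Let $\tilde G$ be the group of all $\gamma\in G(B)$ that preserve $(Y')^*$ and satisfy $\theta\gamma=\rho(\gamma)\theta$ for some $\rho(\gamma)\in G(A)$. The map $\rho:\tilde G\to G(A)$ is a surjective homomorphism. For $y\in Y'$ we have $\gamma|_y\in\tilde G$ and $\rho(\gamma|_y)=\rho(\gamma)|_{\theta(y)}$.

Put $\tilde K=K_B\cap\tilde G$ and $K=\rho(\tilde K)$. Then $K$ is finite and closed under sections. The $F_{Y'}$-set $\tilde K\bs\tilde G$ embeds in $K_B\bs G(B)$ and maps onto $K\bs G(A)$. So $\theta(N_B\cap F_{Y'})$, which has finite index in $F_X$, induces a solvable group on every orbit in $K\bs G(A)$.
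\end{proof}

\section{Examples}\label{sec:ex}

\subsection{A Kazhdan group over two letters}
\begin{proof}[Proof of Theorem \ref{thm:binary}]
It is enough to treat $d=2$. One can always add letters on which every state outputs the same letter and stays in place. This changes neither the group nor bi-reversibility.

Identify binary tapes with $\F_2[[t]]$, and put $u=t^3$ and $z=(1-u)^{-1}$. The ring $\mathcal O=\F_2[t^{\pm1},z]$ is free over $\mathcal O'=\F_2[u^{\pm1},z]$, with basis $1,t,t^2$. Write $\ord$ for the order of a rational function at $t=0$, and $\deg$ for its degree in $t$. Let $L$ be the group of $\mathcal O'$-linear automorphisms of $\mathcal O$ that preserve both $\ord$ and $\deg$. Let
$$P=\{\mu\in\mathcal O:\ \ord\mu\ge0,\ \deg\mu<0\}.$$
The group $G=P\rtimes L$ acts faithfully on $\F_2[[t]]$ by the maps $f\mapsto gf+\mu$.

\begin{enumerate}
\item \textbf{$G$ is Kazhdan.} The elements of $\mathcal O'$ with $\ord\ge0$ and $\deg\le0$ form the ring $R=\F_2[z]$. Orders and degrees in $\mathcal O'$ are multiples of $3$, so the matrices of elements of $L$ have entries in $R$. Hence $L\le\SL_3(R)$. Conversely, $L$ contains all matrices of $\SL_3(R)$ that equal the identity at $u=0$ and at $u=\infty$. Also $z(z-1)R^3\subset P\subset R^3$.

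Thus $G$ has finite index in $R^3\rtimes\SL_3(R)$. The latter is a lattice in $k^3\rtimes\SL_3(k)$, where $k=\F_2((z^{-1}))$. By \cite[Corollary 1.4.16, Theorem 1.7.1]{BHV}, $G$ has (T). In particular it is finitely generated.

\item \textbf{$G$ is generated by a bi-reversible automaton.} Let $\gamma(f)=gf+\mu$ and $x\in\F_2$. Let $y$ be the constant term of $g(x)+\mu$. Then
$$\gamma|_x(f)=t^{-1}g(tf)+t^{-1}\bigl(g(x)+\mu-y\bigr).$$
Since $t$ normalizes $L$ and $\deg g(x)\le0$, this section lies in $G$.

As $t^3$ commutes with $g$, the iterated sections of $\gamma$ have at most three linear parts. Their translation parts have a common denominator $(1-u)^e$, and numerators that are polynomials of degree less than $3e$. So $\gamma$ is finite-state.

Finally, $\gamma|_x$ determines $g$ and $\mu-y$. Because $\mu$ vanishes at $\infty$, it determines $\mu$. Lemma \ref{lem:bir} now applies.\qedhere
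\end{enumerate}
\end{proof}

\subsection{A family of non-linear Kazhdan groups}
\subsubsection{Angles}
Suppose that subgroups $H,H'$ generate a finite group $J$. Let $c(H,H')$ be the maximum of $\|P_HP_{H'}\|$ over the non-trivial irreducible unitary representations of $J$. Here $P_H$ is the projection onto the $H$-fixed vectors. The following two lemmas are standard (compare \cite{DJ,EJ}).

\begin{lemma}\label{lem:crit}
Let $\Gamma$ be generated by subgroups $H_1,H_2,H_3$, any two of which generate a finite group. If $\sum_{j\ne i}c(H_i,H_j)<1$ for each $i$, then $\Gamma$ has property (T).
\end{lemma}
\begin{proof}
In a unitary representation put $Q_i=1-P_{H_i}$. Then
$$Q_iQ_j+Q_jQ_i\ge-c(H_i,H_j)(Q_i+Q_j).$$
To see this, split the representation into irreducible representations of $\langle H_i,H_j\rangle$. Split these into minimal subspaces invariant under both projections, which have dimension at most two. In dimension one the left side is non-negative. In dimension two, $S=Q_i+Q_j$ has eigenvalues $1\pm c$ with $c\le c(H_i,H_j)$, and the left side equals $S(S-1)$.

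It follows that $\Delta=\sum Q_i$ satisfies $\Delta^2\ge\delta\Delta$ for some $\delta>0$. So $0$ is isolated in the spectrum of $\Delta$ whenever it belongs to it. Thus almost invariant vectors give invariant ones.
\end{proof}

\begin{lemma}\label{lem:ab}
Let $H,H'$ be finite, and suppose that the $H$-conjugates of $H'$ generate an abelian group $N$. Then $c(H,H')^2$ is at most the maximum, over non-trivial characters $\chi$ of $N$, of the probability that $\chi$ is trivial on a random $H$-conjugate of $H'$.
\end{lemma}
\begin{proof}
Take a non-trivial irreducible representation of $NH$. If $N$ acts trivially, then $P_H=0$. Otherwise $N$ has no non-zero fixed vector. In that case $P_HP_{H'}P_H=P_HTP_H$, where $T$ is the average of $hP_{H'}h^{-1}$ over $h\in H$. On the $\chi$-eigenspace, $T$ is multiplication by the stated probability.
\end{proof}

\subsubsection{The groups}
Let $m$ be even and $r\ge3$. Put $W=(\Z/m)^r$, and take $Z=W^3$ as alphabet. A tape is a triple of \emph{blocks} $a,b,c\in W^{\N}$, or equivalently $3r$ \emph{digit} tapes $z_1,\dots,z_{3r}$. Define the counter
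$$(\Sigma a)_i=a_1+\dots+a_{i-1}.$$
We write $b\add f$ for the map that adds $f$ to $b$ and changes nothing else. Consider the finite groups
\begin{align*}
H_1&=\{\,b\add\ell(a,\Sigma a)\ :\ \ell:W^2\to W\text{ affine}\,\},\\
H_2&=\{\,c_i\mapsto\pi_{b_i}(c_i)\text{ for all }i\ :\ \pi\in\Alt(W)^W\,\},\\
H_3&=\{\,a\add\lambda(c)\ :\ \lambda\in\End(W)\,\},
\end{align*}
and let $\Gamma_{m,r}=\langle H_1,H_2,H_3\rangle$.

The elements of $H_2$ and $H_3$ act letter by letter. A letter with first block $a_0$ permutes $H_1$ by replacing $\ell(\cdot,\cdot)$ with $\ell(\cdot,\cdot+a_0)$. So $H_1\cup H_2\cup H_3$ is the state set of a bi-reversible automaton generating $\Gamma_{m,r}$.

\begin{proposition}\label{prop:T}
If $2^r>2^{35}m^5r^8$, then $\Gamma_{m,r}$ has property (T).
\end{proposition}
\begin{proof}
We estimate the three angles. Two of them are exponentially small in $r$, and the third stays polynomially far from $1$.
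\begin{enumerate}
\item \textbf{$c(H_3,H_1)^2\le2^{-r}$.} Let $h\in H_1$ have linear part $\Lambda$. Conjugation by $\lambda\in H_3$ multiplies $h$ by the map $n(\Lambda,\lambda)$ given by $b\add\Lambda(\lambda c,\lambda\Sigma c)$. All these conjugates commute, and $n$ is bi-additive.

Let $\chi$ be a non-trivial character of the group they generate. The set of $\lambda$ for which $\chi$ is trivial on the corresponding conjugate of $H_1$ is either empty or a coset of
$$I=\{\lambda:\ \chi(n(\Lambda,\lambda))=1\text{ for all }\Lambda\}.$$
If the set is non-empty then $I\ne\End(W)$, since $\chi\ne1$. Now $I$ is a left ideal, because $n(\Lambda,\mu\lambda)=n(\Lambda\circ(\mu\oplus\mu),\lambda)$. A non-zero module over $M_r(\Z/m)$ is a direct sum of $r$ non-zero abelian groups. So $I$ has index at least $2^r$, and Lemma \ref{lem:ab} applies.

\item \textbf{$c(H_2,H_3)^2\le2m2^{-r}$.} The $H_2$-conjugates of $H_3$ lie in the abelian group of all maps $a\add f(b,c)$, with $f:W^2\to W$. Extend a non-trivial character $\chi$ of the subgroup they generate to this group. It takes the form
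$$f\mapsto\exp\Bigl(\frac{2\pi i}{m}\sum_{b,c\in W}\sum_{j=1}^r\nu_j(b,c)f_j(b,c)\Bigr),\qquad\nu_j:W^2\to\Z/m.$$
It is trivial on the conjugate of $H_3$ by $\pi$ exactly when
\begin{equation}\label{eq:sum}
\sum_{b,c}\nu_j(b,c)\,\pi_b(c)=0\ \text{ in }W,\text{ for all }j.
\end{equation}
If every $\nu_j(b,\cdot)$ is constant, then \eqref{eq:sum} does not depend on $\pi$. It then never holds, since $\chi\ne1$.

Otherwise fix $j$ and $b$ with $\nu_j(b,\cdot)$ non-constant, and fix $\pi_{b'}$ for $b'\ne b$. The function $\nu_j(b,\cdot)$ takes some value $\alpha$ on a set $W_0$ of size at least $|W|/m$, and a value $\beta\ne\alpha$ at some point $c_0$. Let $\pi_b$ first be uniform in $\Sym(W)$, and condition on its values outside $W_0\cup\{c_0\}$. Then $\pi_b(c_0)$ is uniform on a set of more than $|W|/m$ elements. The sum in \eqref{eq:sum} is a constant plus $(\beta-\alpha)\pi_b(c_0)$, so it vanishes for at most $2^{-r}|W|$ of these elements. The probability is thus at most $m2^{-r}$. Passing to $\Alt(W)$ at most doubles it.

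\item \textbf{Short words in $H_1\cup H_2$.} At time $i$, an element of $J=\langle H_1,H_2\rangle$ permutes $(b_i,c_i)$ in a way that depends only on
$$\omega=(a_i,(\Sigma a)_i)\in\Omega=(\Z/m)^{2r}.$$
In particular $J$ is finite. For $\Theta\subset\Omega$ and $\pi\in H_2$, let $\pi^\Theta$ act as $\pi$ when $\omega\in\Theta$, and trivially otherwise. We claim that every $\pi^{\{\omega\}}$ is a word of length at most $L=128mr^2$ in $H_1\cup H_2$. We use the commutator method of Barrington \cite{Ba}.

Every element of $\Alt(W)$ is a commutator \cite{Or}, so we can write $\pi=[\pi',\pi'']$ in $H_2$. For $\beta\in\Z/m$, let $\pi'_{(\beta)}\in H_2$ act as $\pi'$ when the first digit of $b$ is $\beta$, and trivially otherwise. Define $\pi''_{(\beta)}$ likewise. Let $h\in H_1$ add $\omega_j-\alpha$ to the first digit of $b$. Then
\begin{equation}\label{eq:comm}
\pi^{\{\omega_j=\alpha\}}=\prod_{\beta\in\Z/m}\bigl[\pi'_{(\beta)},\,h\pi''_{(\beta)}h^{-1}\bigr].
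\end{equation}
Indeed, if $\omega_j=\alpha$ then $h$ is trivial. If not, the two entries of each commutator have disjoint supports. The word \eqref{eq:comm} has length at most $8m$.

Next, $[\pi'^{\,\Theta},\pi''^{\,\Theta'}]=\pi^{\Theta\cap\Theta'}$. So doubling the number of prescribed coordinates of $\omega$ multiplies the length by at most $4$. All $2r$ coordinates are prescribed after $k$ doublings, where $2^k<4r$. This proves the claim.

\item \textbf{$c(H_1,H_2)\le1-1/(8L^2)$.} Each $N_\omega=\{\pi^{\{\omega\}}:\pi\in H_2\}$ is normal in $J$, and $H_2\le\prod_\omega N_\omega$. Take a non-trivial irreducible representation of $J$. If all $N_\omega$ act trivially, then so does $H_2$, and $P_{H_1}=0$.

Otherwise some $N_\omega$ has no non-zero fixed vector. Let $v$ be an $H_1$-fixed unit vector, at distance $\epsilon$ from the $H_2$-fixed vectors. By (3), every element of $N_\omega$ moves $v$ by at most $2\epsilon L$. The average of the $N_\omega$-orbit of $v$ is $0$, so $2\epsilon L\ge1$. Hence $\|P_{H_2}v\|^2\le1-1/(4L^2)$.
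\end{enumerate}
The hypothesis on $r$ says that $(2m2^{-r})^{1/2}<1/(8L^2)$. So Lemma \ref{lem:crit} applies.
\end{proof}

\begin{lemma}\label{lem:gates}
$\Gamma_{m,r}$ contains every even permutation of $Z$, acting letter by letter. In particular it contains every permutation that neither reads nor changes some digit. It also contains the maps $z_i\add\Sigma z_j$ for all $i\ne j$.
\end{lemma}
\begin{proof}
Translations of $W$ are even, so $\Gamma_{m,r}$ contains $b\add a$, $a\add c$ and $c\add b$. These generate all elementary block matrices, and hence all permutations of the blocks, up to signs. Conjugating $H_2$ by them gives the even permutations of any block controlled by any other block.

Now take a permutation of $c$ applied only when $b=b_0$, and one applied only when $a=a_0$. Their commutator is supported on the line $\{(a_0,b_0)\}\times W$. In this way we obtain the alternating group of every coordinate line of $W^3$. Two alternating groups of degree at least $3$ with intersecting supports generate the alternating group of the union. So we obtain $\Alt(Z)$.

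A permutation that ignores a digit is even, because $m$ is even. This applies to transpositions of digits, so each $z_i\add\Sigma z_j$ is conjugate in $\Gamma_{m,r}$ to an element of $H_1$.
\end{proof}

\noindent\emph{Remark:} It follows that $\Gamma_{m,r}$ is generated by $\Alt(Z)$ and the single map $z_1\add\Sigma z_2$.

\begin{proposition}\label{prop:nonlin}
$\Gamma_{m,r}$ is infinite and is not linear over any field.
\end{proposition}
\begin{proof}
Let $a^1$ and $b^1$ be the first digits of $a$ and $b$. Commutators of the maps $z_i\add\Sigma z_j$ give $b^1\add\Sigma^na^1$ for every $n\ge1$. Use this map as $h$ in \eqref{eq:comm}. For each $\pi\in\Alt(W)$, we get the map that applies $\pi$ to $c_i$ exactly when $(\Sigma^na^1)_i=0$.

These conditions are distinct for distinct $n$, as the tape $a^1=100\cdots$ shows. So they generate an infinite Boolean algebra. Taking products and commutators, we find $\Alt(W)^k$ in $\Gamma_{m,r}$ for every $k$. Hence every finite index subgroup contains a copy of $\Alt(W)$. But a finitely generated linear group is virtually residually a finite $p$-group, for some prime $p$ \cite[Theorem 4.7]{We}.
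\end{proof}

\subsection{Simulation}
\subsubsection{Counting maps}
Let $S,S'$ be finite sets. Call a map $S^{\N}\to S'^{\N}$ an \emph{$m$-counting map} if it is computed by a finite program of the following kind. One builds tapes $s^1,\dots,s^k\in(\Z/m)^{\N}$ in turn. Each is either a letterwise function of the input and the earlier tapes, or $\Sigma$ of an earlier tape. The output is a letterwise function of the input and the $s^j$. Such maps are closed under composition and pairing.

The first lemma is a case of the Krohn--Rhodes decomposition \cite{KR}. The second is Bennett's method of erasing intermediate results \cite{Be}.

\begin{lemma}\label{lem:KR}
Let $D$ be a finite group, and $D'$ a solvable normal subgroup whose order divides $m$. For $(d_i)\in D^{\N}$ put $p_i=d_1\cdots d_{i-1}$. Then $(p_i)$ is obtained from $(p_iD',d_i)$ by an $m$-counting map.
\end{lemma}
\begin{proof}
Choose a section $s:D/D'\to D$ with $s(1)=1$, and put $\eta_i=p_iD'$. The element $d_i'=s(\eta_i)\,d_i\,s(\eta_id_i)^{-1}$ of $D'$ is a function of $(\eta_i,d_i)$, and $p_i=d'_1\cdots d'_{i-1}s(\eta_i)$. So it suffices to compute partial products in $D'$.

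If $D'\ne1$, it has a normal subgroup of prime index dividing $m$. Partial products in the quotient are computed by $\Sigma$. The same reduction and induction on $|D'|$ finish the proof.
\end{proof}

\begin{lemma}\label{lem:clean}
Let $\varphi$ be a permutation of a subset of $(\Z/m)^{\N}$, such that $\varphi$ and $\varphi^{-1}$ are restrictions of $m$-counting maps. For all large $r$ there is $\gamma\in\Gamma_{m,r}$ with $\gamma(v,0,\dots,0)=(\varphi(v),0,\dots,0)$ for all $v$ in this subset.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:gates}, each step of a program can be carried out in $\Gamma_{m,r}$ by adding its result to a fresh digit, provided one digit is left unused. Run the program for $\varphi$ on $z_1$, using $z_3,z_4,\dots$ for the intermediate tapes. Add the output to $z_2$ and undo the program. This gives $(v,\varphi(v),0,\dots,0)$. In the same way subtract $\varphi^{-1}(z_2)$ from $z_1$. Then interchange $z_1$ and $z_2$.
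\end{proof}

\subsubsection{A Kazhdan automaton simulating a given one}
\begin{proposition}\label{prop:suf}
Let $A$ be almost solvable. For some even $m$ and all large $r$, it is simulated by a bi-reversible automaton $B$ with $G(B)\cong\Gamma_{m,r}$. If $K$ is trivial, then $\theta$ is bijective.
\end{proposition}
\begin{proof}
Let $G$, $H$, $K$, $V=UK$ and $C$ be as in the first part of the proof of Proposition \ref{prop:as}. Choose an open $V_0\lhd V$ containing $C$, with $V_0/C$ prosolvable. Put $F=V/V_0$.

In the monoid $M$ let $\hat X=XK$. Then $K\hat XK=\hat X$, and the image of $\hat X$ in $H$ lies in $V$. For $w\in X^*K$ write $[w]$ for its class in $F$.

Put $S=F\times\hat X$. A tape over $S$ is \emph{coherent} if it has the form
$$([w_{i-1}],\xi_i)_{i\ge1},\qquad\text{where }w_0=1,\quad w_i=\xi_1\cdots\xi_i.$$
It is determined by the sequence $(\xi_i)$, which is arbitrary. The $X^*$-components of the $w_i$ are the prefixes of a tape over $X$, which we call the \emph{trace} of the coherent tape.

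\begin{enumerate}
\item \textbf{Lifting $g\in G$ to coherent tapes.} Choose a set $T\subset G$ that contains $g$ and meets each left coset and each right coset of $K$ exactly once. This is possible because a double coset contains equally many left and right cosets, and any two of opposite kinds intersect.

Given $(\xi_i)$, put $t_0=g$. Define $\xi'_i\in\hat X$ and $t_i\in T$ by the equation in $M$
$$t_{i-1}\,\xi_i=\xi'_i\,t_i.$$
It has a unique solution, since every element of $G$ is uniquely a product $kt$ with $k\in K$, $t\in T$. We get a map $\varphi_g$ of the set of coherent tapes to itself. The equation can be rewritten as $t_{i-1}^{-1}\xi'_i=\xi_it_i^{-1}$. So $\varphi_g$ is bijective, and its inverse is the map built from $g^{-1}$ and $T^{-1}$.

With $w'_i=\xi'_1\cdots\xi'_i$ we have $gw_i=w'_it_i$. Hence $\varphi_g$ acts on traces as $g$.

\item \textbf{$\varphi_g$ is the restriction of a counting map.} Let $V_1$ be the normal core in $V$ of $V_0\cap g^{-1}V_0g$. It is open and contains $C$, so $V_0/V_1$ is finite and solvable.

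The class of $w_i$ modulo $V_1$ determines the coset $V_0gw_i$ in $H$. This coset determines $t_i$, because $Vgw_i=Vt_i$ and $V\cap G=K$. It then determines $[w'_i]$, because $w'_i=gw_it_i^{-1}$.

So the $i$-th output letter $([w'_{i-1}],\,t_{i-1}\xi_it_i^{-1})$ is a function of $\xi_i$ and of the class of $w_{i-1}$ in $V/V_1$. By Lemma \ref{lem:KR}, these classes are an $m$-counting function of the coherent tape, as soon as $|V_0/V_1|$ divides $m$. The same holds for $\varphi_g^{-1}$.

\item \textbf{An encoder.} Define an automaton over $S$ with states $(u,\kappa)\in F\times K$. On reading $(e,xd)$, where $e\in F$, $x\in X$ and $d\in K$, it outputs
$$(u\,e\,[\kappa],\ \kappa^{-1}xd\,\kappa)$$
and moves to the state $(u[x],\,d\kappa)$.

Each state permutes the letters, and each input letter permutes the states. Suppose that the output letter is given, with second coordinate $x'k$, where $x'\in X$ and $k\in K$. Then $\kappa x'k=xd\kappa$, so the new state is $(u[\kappa(x')],\,\kappa|_{x'}k)$. This determines $\kappa$ by Lemma \ref{lem:bir}, and then $u$. So the automaton is bi-reversible.

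Let $E$ be the transformation defined by the state $(1,1)$. Starting from $(u,\kappa)$ instead multiplies the first coordinate of all later states by $u$ on the left, and the second by $\kappa$ on the right. Therefore
\begin{equation}\label{eq:E}
\text{the state }(u,\kappa)\text{ acts as }f_{u,\kappa}\circ E,
\end{equation}
where $f_{u,\kappa}$ is the letterwise permutation $(\eta,\xi)\mapsto(u\eta[\kappa],\kappa^{-1}\xi\kappa)$.

Apply $E$ to a tape $(1,x_id_i)_i$, and put $\kappa_i=d_i\cdots d_1$. The second output coordinates are $\xi_i=\kappa_{i-1}^{-1}x_i\kappa_i$, so $w_i=x_1\cdots x_i\kappa_i$. The first output coordinates are $[w_{i-1}]$. Thus the output is coherent, with trace $(x_i)$. Every sequence $(\xi_i)$ occurs, so $E$ maps $(\{1\}\times\hat X)^{\N}$ bijectively onto the coherent tapes.

\item \textbf{The automaton $B$.} Choose an even $m$ divisible by $|S|$, and by the orders $|V_0/V_1|$ that arise in (2) for the states of $A$ and their inverses. As sets, identify the first digit $\Z/m$ with $S\times S_1$. This identifies $Z$ with $S\times Z_1$. Fix $o\in Z_1$ in which the digits $z_2,\dots,z_{3r}$ are zero.

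Let $r$ be large and write $\Gamma=\Gamma_{m,r}$. By Lemma \ref{lem:clean}, for each state $q$ of $A$ there is $\gamma_q\in\Gamma$ which acts as $\varphi_q$ on the coherent tapes over $S\times\{o\}$.

Extend $E$ to $Z$ by letting it ignore the factor $Z_1$. The maps $f_{u,\kappa}$ involve only the first digit, so they lie in $\Gamma$. By \eqref{eq:E}, every section of $E^{-1}\gamma E$, for $\gamma\in\Gamma$, has the form
$$E^{-1}\,f_{u',\kappa'}^{-1}\;\gamma|_z\;f_{u,\kappa}\,E.$$
Thus $E^{-1}\Gamma E$ is a finitely generated subgroup of $\Bat(Z)$, closed under sections. (In the language of \cite{Nek}, conjugation by $E$ is a change of basis in the bimodule of $\Gamma$.) By Lemma \ref{lem:bir} it equals $G(B)$ for a bi-reversible automaton $B$ whose states include all $E^{-1}\gamma_qE$.

Put $Y'=\{1\}\times\hat X\times\{o\}$ and $\theta(1,xd,o)=x$. By (1) and (3), $E^{-1}\gamma_qE$ preserves tapes over $Y'$ and satisfies $\theta\circ E^{-1}\gamma_qE=q\circ\theta$ on them. If $K=1$, then $\theta$ is bijective.\qedhere
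\end{enumerate}
\end{proof}

Theorem \ref{thm:main} follows from Propositions \ref{prop:nec}, \ref{prop:T}, \ref{prop:nonlin} and \ref{prop:suf}.

\begin{proof}[Proof of Corollary \ref{cor:four}]
Every $F_X$-orbit in $G(A)$ is an equivariant image of an orbit on words $q_1^{\pm1}\cdots q_n^{\pm1}$ with a fixed pattern of signs. On these words $F_X$ acts through the iterated wreath product of $n$ copies of $\Sym(Q)$. This group is solvable when $|Q|\le4$, so $A$ is then almost solvable with $K=1$.

For the second statement we use the lattices of Burger and Mozes \cite[\S6]{BM}. For large $k$ and $l$ there is a one-vertex square complex, covered by the product of regular trees $T_{2k}\times T_{2l}$, whose fundamental group has dense projections in the universal groups $U(\Alt(2k))$ and $U(\Alt(2l))$. Let $A$ be the automaton associated with it in \cite{GM}.

By \cite[\S3.1]{GM}, $G(A)$ is free with Cayley graph $T_{2l}$. So $K$ must be trivial. The letters generate a dense subgroup of a vertex stabilizer in $U(\Alt(2l))$. This stabilizer is an infinite iterated wreath product of non-abelian simple alternating groups, so it is not virtually prosolvable. Hence $A$ is not almost solvable.
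\end{proof}

\noindent\emph{Remark:} Theorem \ref{thm:main} concerns actions. It presents $G(A)$ as the restriction of a subgroup of $G(B)$ to a sub-alphabet, or as a factor of such a restriction. We do not know whether every group generated by a bi-reversible automaton embeds, as an abstract group, in a Kazhdan group of the same kind.

\end{document}
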